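\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\title{\bf Quantum Completeness of\\ Locally Symmetric Lorentzian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the wave operator is essentially self-adjoint on every geodesically complete locally symmetric Lorentzian manifold. The isometry group need not be reductive, and nothing is assumed about the fundamental group. In particular, the result covers all complete flat spacetimes, including Margulis spacetimes, and all quotients of Cahen--Wallach spaces. In arbitrary signature we prove the same for complete flat manifolds with completely reducible linear holonomy, and for closed complete flat manifolds with virtually solvable fundamental group. The Schr\"odinger evolution on the quotient is built by averaging over isometries of the universal cover. The averages converge because of a new bound for the mean number of orbit points in a large set.
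\end{abstract}

\section{Introduction}

A pseudo-Riemannian manifold $X$ is called \emph{quantum complete} if the operator $\Box=\operatorname{div}\operatorname{grad}$ is essentially self-adjoint on $C_c^\infty(X)\subset L^2(X)$. This property makes the resolvent of $\Box$, its spectral decomposition and the group $\exp(it\Box)$ canonical. Every complete Riemannian manifold is quantum complete \cite{chernoff}. In Lorentzian signature this is false, even for globally hyperbolic manifolds \cite{kaminski}. Positive results are known under assumptions on the metric at infinity, usually combined with non-trapping of null geodesics \cite{vasy,nakamura,jia}. For closed manifolds, Colin de Verdi\`ere and Le Bihan conjectured that classical and quantum completeness are equivalent \cite{cdv}.

Locally symmetric spaces $X=\Gamma\backslash M$ are a natural class in which to ask whether geodesic completeness implies quantum completeness. The difficulty is that the isometry group of $M$ does not act on $L^2(X)$. Since the isotropy group is non-compact, $L^2(X)$ is not in any evident way a subspace of a unitary representation either. For reductive spaces the self-adjointness problem was raised by Kassel and Kobayashi \cite[Questions 1.1(c)]{kk2}. They solved it for \emph{standard} quotients, under a sphericity assumption. These are the quotients for which $\Gamma$ lies in a reductive group acting properly on $M$. Mehdi and Olbrich \cite{mo} treat compact standard quotients by another method. Neither approach applies to the Poincar\'e group or to the isometry groups of plane waves. As far as we know, the problem was open even for the flat three-dimensional spacetimes of Margulis \cite{margulis}.

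Our goal is to solve the problem in Lorentzian signature: every geodesically complete locally symmetric Lorentzian manifold is quantum complete (Theorem \ref{thm:lor}). We also treat two large classes of flat manifolds of arbitrary signature (Theorem \ref{thm:flat}). The main work lies in the non-reductive spaces. There we use the dynamics of $\Gamma$ itself to transport a counting problem from a distant region to a fixed compact set.

\section{Geometry of Locally Symmetric Spaces}

\subsection{Quotients and Periodization}

Let $X$ be a connected, geodesically complete, locally symmetric pseudo-Riemannian manifold. Its universal cover $M$ is a symmetric space, and $X=\Gamma\backslash M$, where $\Gamma$ acts freely and properly discontinuously by isometries. We write $|E|$ for the volume of a set $E\subset M$. The letters $C,c$ stand for positive constants that may change from line to line. They may depend on $M$ and $\Gamma$, but not on the radii $R,r\ge1$ or on the variable group elements.

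For a function $h$ on $M$ put
\begin{equation}
h^\Gamma=\sum_{\gamma\in\Gamma}h\circ\gamma,\qquad
\|h\|_\Gamma=\big\|\,|h|^\Gamma\big\|_{L^2(X)} .
\end{equation}
The map $h\mapsto h^\Gamma$ sends $C_c^\infty(M)$ onto $C_c^\infty(X)$ and commutes with $\Box$. Unfolding the integral over $X$ gives
\begin{equation}
\|1_E\|_\Gamma^2=\sum_{\gamma\in\Gamma}|\gamma E\cap E|=\int_E\#(\Gamma x\cap E)\,dx .
\end{equation}
If $K\subset M$ is compact, then $\#(\Gamma x\cap K)$ is at most the finite number $m_K=\#\{\gamma:\gamma K\cap K\neq\emptyset\}$. Hence, for every measurable $F\subset M$,
\begin{equation}\label{pack}
\sum_{\gamma\in\Gamma}|\gamma K\cap F|\le m_K|F| .
\end{equation}

We denote by $D$ the closure in $L^2(X)$ of $\Box$ on $C_c^\infty(X)$. Quantum completeness means that $\ker(D^*\mp i)=0$ for both signs.

\subsection{Lorentzian Symmetric Spaces}\label{sec:models}

By the classification of Cahen and Wallach \cite{cw}, a simply connected Lorentzian symmetric space is a product $M=L\times N$. Here $N$ is a simply connected Riemannian symmetric space, possibly a point, and $L$ is one of the following spaces of dimension $m$.
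\begin{itemize}
\item[(I)] Minkowski space.
\item[(II)] A plane wave $L_A$ with $A\ne0$. For a real symmetric matrix $A$, the space $L_A$ is $\RR\times\RR\times\RR^{m-2}$ with
\begin{equation}
g=2\,du\,dv+\langle Ax,x\rangle du^2+|dx|^2,\qquad
\Box=2\partial_u\partial_v-\langle Ax,x\rangle\partial_v^2+\Delta_x .
\end{equation}
Its volume is the Lebesgue measure. Note that $L_0$ is Minkowski space.
\item[(III)] The universal cover of the quadric
\begin{equation}
Q=\{(y,z)\in\RR^a\times\RR^b:\ |y|^2-|z|^2=1\},
\end{equation}
with a constant multiple of the metric $|dy|^2-|dz|^2$. Here $m\ge2$, and $(a,b)=(m,1)$ for de Sitter space or $(a,b)=(2,m-1)$ for anti-de Sitter space.
\end{itemize}
In cases (I) and (II) we absorb the Euclidean factor of $N$ into $L$. Thus $A$ may be singular, and $N$ has no Euclidean factor in these two cases.

\begin{proposition}\label{p:split}
Every isometry of $L\times N$ is a product $\gamma=(\gamma_1,\gamma_2)$ of isometries of the factors.
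\end{proposition}
\pf It is enough to show that the distribution $TL$, and hence its orthogonal complement $TN$, is intrinsically defined. In cases (I) and (II) the Ricci endomorphism is nilpotent on $TL$ and invertible on $TN$. In case (III), $TL$ is spanned by the ranges of those elements of the holonomy algebra that have real spectrum. \eop

\begin{proposition}\label{p:iso}
If $A\neq0$, every isometry of $L_A$ preserves $\partial_v$ up to sign. For any $A$, an isometry that preserves $\partial_v$ up to sign has the form
\begin{equation}\label{pw}
(u,v,x)\mapsto\big(\varepsilon u+u_*,\ \varepsilon F,\ kx+\beta(u)\big),\qquad
F=v-\big\langle\beta'(u),kx+\tfrac12\beta(u)\big\rangle+v_* ,
\end{equation}
where $\varepsilon=\pm1$, $u_*,v_*$ are constants, $k$ is orthogonal and $\beta''=A\beta$.
\end{proposition}
\pf If $A\ne0$, the only parallel null vector fields are the multiples of $\partial_v$, so an isometry multiplies $\partial_v$ by a constant $\lambda$. The Jacobi operator of any vector $U$ with $g(U,\partial_v)=1$ acts on $\partial_v^\perp/\RR\partial_v$ as $-A$. Hence $A$ and $\lambda^2A$ are conjugate, and $\lambda=\pm1$.

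Since $du=g(\partial_v,\cdot)$, an isometry that multiplies $\partial_v$ by $\varepsilon=\pm1$ has the form $(\varepsilon u+u_*,\varepsilon v+\phi(u,x),y(u,x))$. We compare coefficients in the pulled-back metric. The $dx\,dx$ terms give $y=k(u)x+\beta(u)$ with $k(u)$ orthogonal. The $du\,dx$ terms give $\varepsilon\partial_x\phi=-k^T(k'x+\beta')$. Thus the skew matrix $k^Tk'$ is symmetric, and $k$ is constant. The $du^2$ terms give $\beta''=A\beta$ and determine $\phi$ up to a constant. \eop

\subsection{Killing Vector Fields}\label{sec:cas}

Let $M_2$ be a product of flat spaces, simply connected Riemannian symmetric spaces and spaces of type (III). Let $G$ be the simply connected group generated by the translations of the flat factors and the transvections of the other factors. It is the product of a vector group and a semisimple group, so it is unimodular. Put $\pi(g)\varphi=\varphi\circ g^{-1}$.

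The metric of $M_2$ comes from an invariant, generally indefinite, bilinear form on the Lie algebra of $G$, and the Casimir element of this form acts as the wave operator (for Riemannian symmetric spaces see, for example, \cite{avramidi}). Thus there are a basis $Y_1,\dots,Y_d$ and signs $\epsilon_j$ such that
\begin{equation}\label{cas}
\Omega=\sum_j\epsilon_jY_j^2\ \text{ is central in the enveloping algebra},\qquad \pi(\Omega)=\Box_{M_2}.
\end{equation}
We regard the $Y_j$ as left-invariant vector fields on $G$. We write $|g|$ for the distance from $g$ to the identity in the Riemannian metric that makes them orthonormal. Volumes of balls in $G$ grow at most exponentially.

\section{Mean Multiplicity of Orbits}

\subsection{Reduction to a Compact Set}

In this section $\Gamma$ acts properly discontinuously on a product $L\times N$ by maps $\gamma=(\gamma_1,\gamma_2)$. Here $\gamma_1$ preserves volume and $\gamma_2$ is an isometry of the Riemannian symmetric space $N$. The action on $L$ alone need not be proper. Let $B_r\subset N$ be the ball of radius $r$ about a base point $o$.

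\begin{proposition}\label{p:red}
Let $L_R,L_R'\subset L$ be compact sets with $|L'_R|\le CR^c$, and let $K\subset L$ be a fixed compact set. Let $\Gamma_R\subset\Gamma$ be sets of at most $C$ elements, each of which moves $o$ by at most $C\log(2R)$. Suppose that, for all $\gamma\in\Gamma$,
\begin{equation}\label{star}
|\gamma_1L_R\cap L_R|\le CR^c\sum_{\delta\in\Gamma_R}|\gamma_1\delta_1K\cap L'_R| .
\end{equation}
Then
\begin{equation}\label{growth}
\|1_{L_R\times B_r}\|_\Gamma\le CR^ce^{cr}.
\end{equation}
\end{proposition}
\pf Put $E=L_R\times B_r$. If $\gamma E$ meets $E$, then $\gamma_2$ moves $o$ by at most $2r$. So $\gamma_2\delta_2B_1\subset B_{r'}$ for $\delta\in\Gamma_R$, where $r'=2r+C\log(2R)+1$. Therefore
\[
|\gamma E\cap E|\le CR^c\,\frac{|B_r|}{|B_1|}\sum_{\delta\in\Gamma_R}\big|\gamma\delta(K\times B_1)\cap(L'_R\times B_{r'})\big| .
\]
Now sum over $\gamma$, apply (\ref{pack}) to $K\times B_1$, and use $|B_r|\le Ce^{cr}$. \eop

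\subsection{Flat Spaces}

Let $L=\RR^n$, and let each $\gamma_1$ be affine with linear part $\ell(\gamma)$ of determinant $\pm1$. Fix a Euclidean norm, and let $L_R$ be the ball of radius $R$ about the origin. Let $\sigma_1(\gamma)\ge\dots\ge\sigma_n(\gamma)$ be the singular values of $\ell(\gamma)$. We use two subspaces:
\begin{itemize}
\item $W_T(\gamma)$ is the span of the right singular vectors with $\sigma_i\le T$. Thus $|\ell(\gamma)w|\le T|w|$ for $w\in W_T(\gamma)$.
\item $V^+(\gamma)$ is the real invariant subspace of $\ell(\gamma)$ that belongs to the eigenvalues of modulus greater than $1$.
\end{itemize}

\begin{definition}
The group $\Gamma$ is \emph{transversally expanding} if there are $T\ge1$ and a finite set $\Lambda\subset\Gamma$ with the following property. For every $\gamma\in\Gamma$ there is $\delta\in\Lambda$ such that each $z\in\RR^n$ can be written as
\begin{equation}\label{T}
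z=w+y,\qquad w\in W_T(\gamma),\quad y\in V^+(\delta),\quad |w|+|y|\le T|z| .
\end{equation}
\end{definition}

\begin{proposition}\label{p:flat}
If $\Gamma$ is transversally expanding, then (\ref{growth}) holds.
\end{proposition}
\pf Put $\mu(\gamma)=\prod_i\max(\sigma_i(\gamma),1)^{-1}$. The set $\{\zeta:|\zeta|\le1,\ |\ell(\gamma)\zeta|\le1\}$ has volume comparable to $\mu(\gamma)$, with constants depending only on $n$. Differences of points of $L_R\cap\gamma_1^{-1}L_R$ lie in $2R$ times this set. Hence
\begin{equation}\label{up}
|\gamma_1L_R\cap L_R|\le CR^n\mu(\gamma).
\end{equation}

Suppose that $x\in L_R$ and $\gamma_1x\in L_R$, and choose $\delta\in\Lambda$ as in (\ref{T}). Let $V^{\le}$ be the invariant complement of $V^+(\delta)$. The affine map induced by $\delta_1$ on $\RR^n/V^\le$ has a fixed point. Let $o_\delta\in V^+(\delta)$ represent it. The eigenvalues of $\ell(\delta)$ on $V^\le$ have modulus at most $1$, so for $j\geq0$
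\[
|\delta_1^jo_\delta|\le C(1+j)^n .
\]
On $V^+(\delta)$ the norm of $\ell(\delta)^{-j}$ is at most $Ce^{-\kappa j}$ for some $\kappa>0$.

Take $j=\lceil C_0\log(2R)\rceil$, and decompose $x-\delta_1^jo_\delta=w+y$ by (\ref{T}). If the constant $C_0$ is large enough, then $|\ell(\delta)^{-j}y|\le1$. Moreover $|w|\le CR$. The point $z_0=o_\delta+\ell(\delta)^{-j}y$ satisfies $\delta_1^jz_0=x-w$. Thus
\[
|z_0-o_\delta|\le1,\qquad |\gamma_1\delta_1^jz_0|\le R+T|w|\le CR .
\]

Now let $\eta=\|\ell(\delta)^{-j}\|^{-1}$, so that $C^{-1}R^{-c}\le\eta\le1$. Consider the points $z_0+\ell(\delta)^{-j}\zeta$ with $|\zeta|\le\eta$ and $|\ell(\gamma)\zeta|\le1$. They lie within distance $2$ of $o_\delta$, and $\gamma_1\delta_1^j$ maps them into $L_{CR}$. They fill a volume of at least $C^{-1}\eta^n\mu(\gamma)$. If $K$ contains the balls of radius $2$ about all the points $o_\delta$, we obtain
\[
|\gamma_1\delta_1^jK\cap L_{CR}|\ge C^{-1}R^{-c}\mu(\gamma).
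\]
Together with (\ref{up}) this gives (\ref{star}) for $\Gamma_R=\{\delta^j:\delta\in\Lambda\}$. These elements move $o$ by at most $Cj$, so Proposition \ref{p:red} applies. \eop

The cone argument in the next proof is the usual way of producing proximal elements; compare \cite{ams1}.

\begin{proposition}\label{p:T}
For a suitable Euclidean norm, $\Gamma$ is transversally expanding in each of the following cases:
\begin{itemize}
\item[(a)] the group $\ell(\Gamma)$ acts completely reducibly on $\RR^n$;
\item[(b)] $\ell(\Gamma)\subset O(1,n-1)$, and some $\ell(\delta)$ has a null eigenvector with eigenvalue of modulus different from $1$.
\end{itemize}
\end{proposition}
\pf (a) The Zariski closure $H$ of $\ell(\Gamma)$ in $GL_n(\RR)$ is reductive. By Mostow's theorem \cite{mostow} we can choose the norm so that $H$ is closed under transposition. Then both factors of the polar decomposition of an element of $H$ belong to $H$.

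Suppose that the assertion is false. Enumerate $\Gamma$, and let $\gamma_\nu$ violate the definition for $T=\nu$ and for $\Lambda$ consisting of the first $\nu$ elements. Write $\ell(\gamma_\nu)=k_\nu p_\nu$ with $k_\nu$ orthogonal and $p_\nu$ positive. After passing to a subsequence, we may assume the following:
\begin{itemize}
\item $k_\nu\to k\in H$;
\item the largest $e$ singular values tend to infinity, and the others stay bounded;
\item the span $E_\nu$ of the corresponding $e$ eigenvectors of $p_\nu$ converges to a subspace $E$.
\end{itemize}
Then $E_\nu^\perp\subset W_\nu(\gamma_\nu)$ for large $\nu$. It suffices to find one $\delta\in\Gamma$ with
\begin{equation}\label{trans}
V^+(\delta)+E^\perp=\RR^n .
\end{equation}
Indeed, this condition is open in $E$. So (\ref{T}) would hold for $\gamma_\nu$ and $\delta$ with a constant independent of large $\nu$, which is a contradiction.

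If $e=0$, any $\delta$ will do. Otherwise let $P$ be the orthogonal projection onto $E$. The set of $f\in H$ for which $Pfk|_E$ is invertible is Zariski open and contains $k^{-1}$. So it contains some $f=\ell(\gamma)$, $\gamma\in\Gamma$. The transpose $Pk^Tf^T|_E$ is invertible as well. Hence there are $\theta>0$ and a cone ${\cal C}=\{y:|y-Py|\le\theta|Py|\}$ such that, for large $\nu$ and $y\in{\cal C}$, the $E_\nu$-component of $k_\nu^Tf^Ty$ has length at least $\theta|y|$.

Put $\delta=\gamma\gamma_\nu$. For $y\in{\cal C}$, the vector $\ell(\delta)^Ty=p_\nu k_\nu^Tf^Ty$ has an $E_\nu$-component of length at least $\theta\sigma_e(\gamma_\nu)|y|$. Its $E_\nu^\perp$-component has length at most $C|y|$. So, for $\nu$ large, $\ell(\delta)^T$ maps ${\cal C}$ into itself and at least doubles lengths there. Thus every non-zero vector of $E$ grows exponentially under iteration of $\ell(\delta)^T$. On the other hand, $V^+(\delta)^\perp$ is the invariant subspace of $\ell(\delta)^T$ that belongs to the eigenvalues of modulus at most $1$. It therefore meets $E$ trivially, which is (\ref{trans}).

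(b) Use the standard Euclidean norm. The singular values of a Lorentz transformation are $\sigma,1,\dots,1,\sigma^{-1}$. So $W_1(\gamma)$ is either $\RR^n$ or a degenerate hyperplane. The spaces $V^+(\delta)$ and $V^+(\delta^{-1})$ contain two distinct null lines, while a degenerate hyperplane contains only one. The set of degenerate hyperplanes is compact, so (\ref{T}) holds with $\Lambda=\{\delta,\delta^{-1}\}$ and $T$ large. \eop

\begin{proposition}\label{p:solv}
Let $N$ be a point, let $\Gamma$ be virtually solvable, and let $\Gamma\backslash\RR^n$ be compact. Then $\|1_{L_R}\|_\Gamma\le CR^n$.
\end{proposition}
\pf By a theorem of Fried and Goldman \cite[\S1]{fg}, a subgroup $\Gamma'\subset\Gamma$ of finite index is a cocompact lattice in a Lie group $S$ that acts simply transitively on $\RR^n$ by affine maps. The group $S$ is unimodular, and it preserves Lebesgue measure because $\Gamma'$ does. So, for a suitable Haar measure, $\int_S|gE\cap F|\,dg=|E||F|$.

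Choose a compact neighborhood $U$ of the identity in $S$ whose translates $\gamma U$, $\gamma\in\Gamma'$, are disjoint. For $g\in\gamma U$ we have $\gamma L_R\subset gL_{CR}$. Hence
\[
\operatorname{vol}(U)\sum_{\gamma\in\Gamma'}|\gamma L_R\cap L_R|\le\int_S|gL_{CR}\cap L_R|\,dg\le CR^{2n}.
\]
Finally, $\Gamma$ is a finite union of cosets of $\Gamma'$, so $(1_{L_R})^\Gamma\le C(1_{L_{CR}})^{\Gamma'}$. \eop

\subsection{Plane Waves}

For a compact interval $I$ let
\begin{equation}
S(I,R)=\{(u,v,x)\in L_A:\ u\in I,\ |v|\le R,\ |x|\le R\}.
\end{equation}

\begin{proposition}\label{p:pw}
Let $L=L_A$, where $A=0$ is allowed, and suppose that every $\gamma_1$ is an isometry that preserves $\partial_v$ up to sign. Then (\ref{growth}) holds for $L_R=S(I,R)$, with constants that depend on $I$.
\end{proposition}
\pf Choose $a_0>0$ such that all solutions of $\beta''=A\beta$ satisfy
\[
|\beta'(u)-\beta'(u_0)|\le\tfrac1{12}\big(|\beta(u_0)|+|\beta'(u_0)|\big)\qquad\text{for } |u-u_0|\le a_0 .
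\]
By the triangle inequality we may assume that $I$ has length $a_0$. Let $I'$ and $I''$ be its closed neighborhoods of radii $a_0$ and $2a_0$. We verify (\ref{star}) with $\Gamma_R=\{1\}$, $K=S(I',1)$ and $L'_R=S(I'',CR^2)$.

Write $\gamma_1$ in the form (\ref{pw}), and suppose that it maps a point $(u_0,v_0,x_0)\in L_R$ into $L_R$. Then $|\beta(u_0)|\le2R$, $|F(u_0,v_0,x_0)|\le R$, and the map $u\mapsto\varepsilon u+u_*$ sends $I'$ into $I''$. Put $\sigma=|\beta'(u_0)|$, and let $C_1$ be a large constant depending only on $A$.

If $\sigma\le C_1R$, then $|\beta|,|\beta'|\le CR$ on $I'$. So $\gamma_1K\subset L'_R$, and (\ref{star}) is clear.

Let $\sigma>C_1R$. For $|u-u_0|\le a_0$ we have $|\beta'(u)-\beta'(u_0)|\le\sigma/4$, and therefore
\begin{equation}\label{beta}
\tfrac34\sigma|u-u_0|\le|\beta(u)-\beta(u_0)|\le\tfrac54\sigma|u-u_0| .
\end{equation}
The interval $J=\{|u-u_0|\le25R/\sigma\}$ lies in this range, and $|\beta|\le34R$ on $J$. Since
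\[
\partial_uF=-\tfrac12|\beta'|^2-\big\langle A\beta,kx+\tfrac12\beta\big\rangle ,
\]
taking $C_1$ large gives
\begin{equation}\label{mono}
\tfrac14\sigma^2\le-\partial_uF\le\sigma^2\qquad\text{for } u\in J,\ |x|\le R .
\end{equation}

At a point of $L_R\cap\gamma_1^{-1}L_R$ we have $|\beta(u)|\le2R$, so $u\in J$ by (\ref{beta}). We also have $|F|\le R$. For fixed $(v,x)$, (\ref{mono}) confines $u$ to an interval of length $8R/\sigma^2$. Hence
\[
|\gamma_1L_R\cap L_R|\le CR^m\sigma^{-2}.
\]

Next, let $|v|\le1$ and $|x|\le1$. Comparison with the point $(u_0,v_0,x_0)$ gives $|F(u_0,v,x)|\le5\sigma R$. By (\ref{mono}), $F(\cdot,v,x)$ has a zero within distance $20R/\sigma$ of $u_0$. Around this zero, $|F|\le1$ on a subinterval of $J$ of length $2\sigma^{-2}$. The corresponding points of $K$ are mapped into $L'_R$. Thus $|\gamma_1K\cap L'_R|\ge C^{-1}\sigma^{-2}$, and (\ref{star}) follows. \eop

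\subsection{De Sitter and Anti-de Sitter Spaces}

On $Q$ write $y=\rho\omega$, where $\omega\in S^{a-1}$ and $\rho=(1+|z|^2)^{1/2}$. Up to a constant factor, the volume is $\rho^{a-2}d\omega\,dz$. Put $Q_R=\{|z|\le R\}$. If $a\ge3$, then $L=Q$, and we set $L_R=Q_R$. If $a=2$, then $L$ has coordinates $(\tau,z)$ with $\omega=(\cos\tau,\sin\tau)$, and we set $L_R=\{|\tau|\le R,\ |z|\le R\}$.

\begin{proposition}\label{p:quad}
Let $L$ be of type (III), and let every $\gamma_1$ be an isometry. Then (\ref{growth}) holds.
\end{proposition}
\pf The isometry $\gamma_1$ covers an element $g=k\alpha k'$ of $O(a,b)$. Here $k,k'\in O(a)\times O(b)$, and $\alpha$ multiplies $y_i\pm z_i$ by $\sigma_i^{\pm1}$ for $i\le\min(a,b)\le2$, with $\sigma_1\ge\sigma_2\ge1$. We put $\sigma_2=1$ if $b=1$. We first show that
\begin{equation}\label{quad}
|gQ_R\cap Q_R|\le CR^c\,|gQ_1\cap Q_{CR^2}| .
\end{equation}
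We may assume that $g=\alpha$ and that the left side is not zero.

On $Q_R\cap\alpha^{-1}Q_R$ we have $|y_i+z_i|\le3R/\sigma_i$ and $|y_i-z_i|\le3R$. If $a=2$ and $b\ge2$, the equation of $Q$ gives $1\le18R^2/\sigma_2$. So in all cases $\sigma_2\le18R^2$.

For fixed $\omega,z_2,\dots,z_b$, the derivative of $y_1+z_1=\rho\omega_1+z_1$ with respect to $z_1$ lies between $(2\rho^2)^{-1}$ and $2$. The lower bound shows that the left side of (\ref{quad}) is at most $CR^c/\sigma_1$. If $|\omega_1|\le1/4$ and $|(z_2,\dots,z_b)|\le1/2$, then $y_1+z_1$ vanishes for some $|z_1|\le1/3$. The upper bound then shows that $\{x\in Q_1:|y_1+z_1|\le1/\sigma_1\}$ has volume at least $C^{-1}/\sigma_1$. The map $\alpha$ sends this set into $Q_{C\sigma_2}$. This proves (\ref{quad}), and with it (\ref{star}) for $a\ge3$.

Let $a=2$. The $y$-component of $\alpha(y,z)$ is never a negative multiple of $y$, since that would force $|y_i|\le|z_i|$ for each $i$. The same holds along the one-parameter group through $\alpha$. So one lift of $\alpha$ changes $\tau$ by less than $\pi$ everywhere. Lifts of $k$ and $k'$ act by $\tau\mapsto\pm\tau+\mathrm{const}$. Hence there are a sign $\varepsilon$ and a constant $\tau_*$ with
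\begin{equation}\label{tau}
|\tau\circ\gamma_1-\varepsilon\tau-\tau_*|<\pi .
\end{equation}
If $\gamma_1L_R$ meets $L_R$, then $|\tau_*|\le2R+\pi$. So $\gamma_1$ maps $K=\{|\tau|\le\pi,\ |z|\le1\}$ into $\{|\tau|\le CR\}$. The set $K$ covers $Q_1$, and $L_R$ covers $Q_R$ at most $CR$ times. Therefore (\ref{quad}) implies (\ref{star}) with $\Gamma_R=\{1\}$ and $L'_R=L_{CR^2}$. \eop

\noindent{\bf Remarks.} These estimates concern the mean of the counting function. The pointwise bounds of \cite{kk1} require a quantitative form of properness, called sharpness. Without it, a single orbit in three-dimensional anti-de Sitter space can grow arbitrarily fast \cite{kannaka}. Note also that Proposition \ref{p:pw} gives no control on the dependence on $I$. We compensate for this below by using solutions that propagate with finite speed in $u$.

\section{Schr\"odinger Evolution}

\subsection{Kernels on the Isometry Group}

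On Riemannian symmetric spaces the heat semigroup can be written as a Gaussian average of isometries, with the indefinite form (\ref{cas}) in the exponent \cite{avramidi}. We use an average of this kind for $\exp(it\Box)$. To make the kernel decay, we damp it with the elliptic operator ${\cal L}=\sum_jY_j^2$. The estimate follows Davies' method of exponential weights \cite{davies}.

We need the following facts about the right regular representation of $G$ on $L^2(G)$ \cite{nelson,ns}. The operators ${\cal L}$ and $\Omega$ are essentially self-adjoint on the space of smooth vectors. This space is the intersection of the domains of all powers of the closure of ${\cal L}$. The unitary group $e^{it\Omega}$ commutes with the representation, and hence with $e^{s{\cal L}}$.

\begin{proposition}\label{p:ker}
Let $k_0\in C_c^\infty(G)$, $s>0$ and $k(t)=e^{s{\cal L}}e^{it\Omega}k_0$. For every $\lambda>0$ the curve $k(t)$ is continuously differentiable in $L^1(G,e^{\lambda|g|}dg)$, and $k'=i\Omega k$. In the same space, $k(0)\to k_0$ as $s\to0$.
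\end{proposition}
\pf The function $\kappa(\theta)=e^{\theta s{\cal L}}e^{i\theta t\Omega}k_0$, $0\le\theta\le1$, is a smooth vector and solves $\partial_\theta\kappa=\sum_j(s+it\epsilon_j)Y_j^2\kappa$. Let $\rho=\min(|g|,\rho_0)$ for a constant $\rho_0$, so that $\sum_j|Y_j\rho|^2\le1$ almost everywhere. Integration by parts gives
\begin{align*}
\partial_\theta\|e^{\lambda\rho}\kappa\|^2
&\le-2s\|e^{\lambda\rho}\nabla\kappa\|^2+4\lambda\sqrt{s^2+t^2}\,\|e^{\lambda\rho}\nabla\kappa\|\,\|e^{\lambda\rho}\kappa\|\\
&\le2\lambda^2(s+t^2/s)\,\|e^{\lambda\rho}\kappa\|^2 .
\end{align*}
Letting $\rho_0\to\infty$, we obtain
\begin{equation}\label{dav}
\|e^{\lambda|g|}k(t)\|_{L^2}\le e^{\lambda^2(s+t^2/s)}\,\|e^{\lambda|g|}k_0\|_{L^2}.
\end{equation}
The same bound applies with $\Omega k_0$ and $\Omega^2k_0$ in place of $k_0$, that is, to the first two $t$-derivatives of $k$. By Taylor's formula, $k$ is $C^1$ in every weighted $L^2$ space. Since balls grow at most exponentially, the same is true in every weighted $L^1$ space. Finally, $k(0)\to k_0$ in $L^2$ as $s\to0$, and (\ref{dav}) bounds $k(0)$ in all weighted $L^2$ spaces uniformly for $s\le1$. This gives the last assertion. \eop

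\subsection{Evolution on Plane Waves}

Let ${\cal S}_I$ be the space of Schwartz functions on $L_A$ that are supported in $\{u\in I\}$. Let $\hat h(u,p,x)$ denote the Fourier transform of $h$ in $v$.

\begin{proposition}\label{p:ev}
Suppose that $\hat h_0\in C_c^\infty$. Then the equation $\partial_th=i\Box h$ has a solution with $h(0)=h_0$, defined for all $t\in\RR$. On each bounded time interval it is a smooth curve in some ${\cal S}_I$.
\end{proposition}
\pf After the Fourier transform, $\Box$ becomes $2ip\partial_u+\Delta_x+p^2\langle Ax,x\rangle$. So we put
\begin{equation}
\hat h(t,u,p,\cdot)=\exp\big[it\big(\Delta_x+p^2\langle Ax,x\rangle\big)\big]\,\hat h_0(u-2tp,p,\cdot).
\end{equation}
The exponential is an element of the metaplectic group that depends smoothly on $(t,p)$. This group acts smoothly on the Schwartz space in $x$, which is its space of smooth vectors. The support in $(u,p)$ stays bounded for bounded $t$. \eop

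\subsection{A Criterion for Self-Adjointness}

\begin{theorem}\label{thm:crit}
Let $M=M_1\times M_2$, where $M_1$ is a point or a plane wave $L_A$, and $M_2$ and $G$ are as in Section \ref{sec:cas}. Suppose that for every compact interval $I$ and every compact set $K\subset M_2$ there are constants $C,c$ such that
\begin{equation}\label{hyp}
\|1_{S(I,R)\times gK}\|_\Gamma\le CR^ce^{c|g|}\qquad(R\ge1,\ g\in G).
\end{equation}
If $M_1$ is a point, $S(I,R)$ denotes this point. Then $X=\Gamma\backslash M$ is quantum complete.
\end{theorem}
\pf Let $D^*\psi=\pm i\psi$. We show that $\psi=0$.

\emph{Step 1.} Let $w(t)\in\Dom D$, $t\in\RR$, be a $C^1$ curve in $L^2(X)$ with $w'=iDw$. Since $D$ is symmetric, $\|w(t)\|$ is constant. On the other hand, $\langle w(t),\psi\rangle=e^{\pm t}\langle w(0),\psi\rangle$. Hence $\langle w(0),\psi\rangle=0$.

\emph{Step 2.} Let $f\in{\cal S}_I$, and let $\varphi\in C_c^\infty(M_2)$ be supported in $K$. We bound $|f|$ by a series of the functions $1_{S(I,R)}$, $R=1,2,\dots$, with rapidly decreasing coefficients. Then (\ref{hyp}) gives
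\begin{equation}\label{semi}
\|f\otimes\pi(g)\varphi\|_\Gamma\le q(f)\,\|\varphi\|_\infty\,e^{c|g|},
\end{equation}
where $q$ is a continuous seminorm on ${\cal S}_I$. Functions of compact support are dense in ${\cal S}_I$, and $\Box$ acts continuously on this space. So the periodization of $f\otimes\pi(g)\varphi$ lies in $\Dom D$, and $D$ acts on it by applying $\Box$ before periodizing.

Take $h(t)$ from Proposition \ref{p:ev}, or $h=1$ if $M_1$ is a point, and put
\[
\Psi(t,g)=\big(h(t)\otimes\pi(g)\varphi\big)^\Gamma .
\]
This is a smooth function with values in $L^2(X)$. Applying $Y_j$ to it amounts to replacing $\varphi$ by $\pi(Y_j)\varphi$. By (\ref{semi}), $\Psi$, $D\Psi$ and all derivatives of $\Psi$ along $\partial_t$ and the $Y_j$ are $O(e^{c|g|})$, locally uniformly in $t$. By (\ref{cas}),
\begin{equation}\label{eq}
(\partial_t+i\Omega)\Psi=iD\Psi .
\end{equation}

\emph{Step 3.} With $k(t)$ from Proposition \ref{p:ker}, define
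\begin{equation}
w(t)=\int_Gk(t,g)\,\Psi(t,g)\,dg .
\end{equation}
This is a $C^1$ curve in $L^2(X)$. Since $D$ is closed, $w(t)\in\Dom D$ and $Dw=\int k\,D\Psi\,dg$.

We claim that $\int(\Omega k)\Psi\,dg=\int k\,\Omega\Psi\,dg$. To see this, replace $\Psi$ by $\chi\Psi$, where $\chi$ is the convolution of the indicator function of a large ball with a fixed smooth bump of integral one. The identity holds for $\chi\Psi$, because $G$ is unimodular. The left-invariant derivatives of $\chi$ are bounded independently of the ball, so dominated convergence proves the claim.

Now $k'=i\Omega k$ and (\ref{eq}) give $w'=iDw$. By Step 1, $\langle w(0),\psi\rangle=0$. Let first $s\to0$, and then let $k_0$ tend to the delta function at the identity. We obtain
\[
\big\langle(h_0\otimes\varphi)^\Gamma,\psi\big\rangle=0 .
\]
Every $f\in C_c^\infty(M_1)$ is a limit in some ${\cal S}_I$ of admissible functions $h_0$: it suffices to cut off $\hat f$ in $p$. By (\ref{semi}), the lift of $\psi$ to $M$ is orthogonal to all products $f\otimes\varphi$ of test functions. Hence $\psi=0$. \eop

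\section{Quantum Completeness}

\subsection{Lorentzian Manifolds}

\begin{theorem}\label{thm:lor}
On every geodesically complete locally symmetric Lorentzian manifold $X$, the operator $\Box$ is essentially self-adjoint on $C_c^\infty(X)$.
\end{theorem}
\pf We may assume that $X$ is connected. Write $X=\Gamma\backslash(L\times N)$ as in Section \ref{sec:models}. By Proposition \ref{p:split}, $\Gamma$ acts by product maps. We check (\ref{hyp}) in each case. On a flat or Riemannian factor, an element $g\in G$ moves a fixed compact set by a distance of at most $C(1+|g|)$.

\emph{Case (II).} Take $M_1=L_A$ and $M_2=N$. Then (\ref{hyp}) follows from Propositions \ref{p:iso} and \ref{p:pw}.

\emph{Case (I).} Suppose first that Proposition \ref{p:T} applies. Take $M_1$ to be a point and $M_2=L\times N$. Then (\ref{hyp}) follows from Proposition \ref{p:flat}.

Otherwise $\ell(\Gamma)$ is not completely reducible, so it preserves a degenerate subspace. It then preserves the radical of this subspace, which is a null line. Since condition (b) of Proposition \ref{p:T} also fails, $\ell(\Gamma)$ acts on this line by $\pm1$. We identify $L$ with $L_0$ so that the line is spanned by $\partial_v$, and we conclude from Proposition \ref{p:pw} as in case (II).

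\emph{Case (III).} Take $M_1$ to be a point and $M_2=L\times N$. An element $g\in G$ is a product of at most $|g|+1$ elements of the unit ball. Each of these acts on $\RR^{a+b}$ with bounded norm and, if $a=2$, changes $\tau$ by a bounded amount, by (\ref{tau}). Hence $gK\subset L_R\times B_r$ with $R\le Ce^{c|g|}$ and $r\le C(1+|g|)$. So (\ref{hyp}) follows from Proposition \ref{p:quad}.

In all cases Theorem \ref{thm:crit} applies. \eop

\subsection{Flat Manifolds of Arbitrary Signature}

\begin{theorem}\label{thm:flat}
Let $X=\Gamma\backslash\RR^{n_+,n_-}$ be a complete flat pseudo-Riemannian manifold of dimension $n=n_++n_-$. Suppose that either
\begin{itemize}
\item[(a)] its linear holonomy representation is completely reducible, or
\item[(b)] $X$ is compact and $\Gamma$ is virtually solvable.
\end{itemize}
Then $X$ is quantum complete. Moreover, for every Schwartz function $f$ and every $t\neq0$,
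\begin{equation}\label{fres}
\big(e^{itD}f^\Gamma\big)(x)=\frac{e^{-i\pi(n_+-n_-)\operatorname{sgn}(t)/4}}{(4\pi|t|)^{n/2}}
\sum_{\gamma\in\Gamma}\int_{\RR^n}\exp\Big(\frac{i\,g(\gamma x-y,\gamma x-y)}{4t}\Big)f(y)\,dy ,
\end{equation}
where the series converges absolutely almost everywhere and in $L^2(X)$.
\end{theorem}
\pf By Propositions \ref{p:flat} and \ref{p:T} in case (a), and by Proposition \ref{p:solv} in case (b), we have $\|1_{L_R}\|_\Gamma\le CR^c$. This gives (\ref{hyp}) for the group of translations, so $D$ is self-adjoint.

The same bound shows that $\|\cdot\|_\Gamma$ is a continuous seminorm on the Schwartz space. Hence periodization maps this space continuously into $\Dom D$. The free evolution $e^{it\Box}f$ is a smooth curve of Schwartz functions, given by the Fresnel integral. Its periodization solves $w'=iDw$ with $w(0)=f^\Gamma$, and so it equals $e^{itD}f^\Gamma$. \eop

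\subsection{Examples}

Theorem \ref{thm:lor} applies to all Margulis spacetimes \cite{margulis}, including those with parabolic holonomy or infinitely generated fundamental group. It also applies to all quotients of Cahen--Wallach spaces, compact or not. Closed Lorentzian manifolds of constant curvature are geodesically complete \cite{carriere,klingler}, so all of them are quantum complete.

Part (a) of Theorem \ref{thm:flat} covers the examples of Abels, Margulis and Soifer \cite{ams2} with linear part Zariski dense in $SO(2k+2,2k+1)$. It also covers Smilga's quotients of semisimple Lie algebras \cite{smilga}, with the metric given by the Killing form. Part (b) covers every closed complete flat manifold for which the Auslander conjecture holds.

\section{Conclusion}

For quotients by infinite groups, essential self-adjointness of the wave operator on locally symmetric spaces had been obtained in \cite{kk2,mo} for standard quotients of reductive spaces. Those proofs pass to a reductive subgroup that contains $\Gamma$ and acts properly. We have shown that in Lorentzian signature geodesic completeness alone is enough, whether or not the space is reductive. This answers the question of \cite{kk2} for Lorentzian symmetric spaces. It also proves the implication from geodesic to quantum completeness, conjectured in \cite{cdv}, for closed locally symmetric Lorentzian manifolds.

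We have not settled the corresponding problem in all signatures. The criterion of Theorem \ref{thm:crit} does not depend on the signature, but the estimates of Section 3 do. In Lorentzian signature, a flat holonomy group that is not transversally expanding preserves a null vector up to sign, and this provides finite propagation speed. In higher index it may preserve an isotropic subspace without preserving any vector in it. We do not know whether every complete flat manifold of this kind is quantum complete.

\end{document}
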